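\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\bv}{{\mathbf v}}
\newcommand{\bw}{{\mathbf w}}
\newcommand{\bb}{{\mathbf b}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\tS}{{\tilde S}}

\begin{document}

\title[Decay of waves among slowly separating bodies]
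{Local decay of waves on asymptotically flat space-times with slowly separating bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tataru proved a $t^{-3}$ decay rate for linear waves on stationary asymptotically flat space-times. We extend his theorem to space-times containing finitely many such stationary bodies in motion, whose mutual distances may grow at an arbitrarily small polynomial rate. The limiting velocities may coincide, so parabolic and hierarchical motions are included. Local energy decay is assumed only for each body in isolation, together with a polynomial energy bound for the system. We prove the latter bound when the bodies do not approach each other and satisfy a red shift condition. For expanding systems of subextremal Kerr black holes this gives Price's law unconditionally, with its leading term.
\end{abstract}

\maketitle

\section{Introduction}

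Price's law \cite{Price} predicts that scalar waves outside a black hole decay locally like $t^{-3}$. Tataru \cite{T} proved the bound $\la t+r\ra^{-1}\la t-r\ra^{-2}$ on a large class of stationary asymptotically flat space-times, assuming uniform energy bounds and weak local energy decay. The purpose of this article is to obtain the same bound for a system of $N$ such bodies which separate as slowly as $t^\delta$, for any $\delta>0$. The motivating examples are the parabolic escapes of celestial mechanics \cite{MS}, where distances grow like $t^{2/3}$. A light ray can then travel between two bodies $T^{1/3}$ times during the interval $[T,2T]$, and each encounter may lose derivatives.

We write $r=|x|$, $\p=(\p_t,\nabla)$ and $\Box=-\p_t^2+\Delta$, and $m$ is the Minkowski metric. A function of $x$ belongs to $S(r^k)$ if $|\nabla^jf|\lesssim \la r\ra^{k-j}$ for all $j$. It belongs to $l^1S(r^k)$ if the best constants on dyadic shells are summable. The smooth cutoff $\chi_{>R}$ vanishes below $R$ and equals $1$ above $2R$.

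\begin{definition}\label{d:body}
A body is a smooth Lorentzian metric $g_a$ and a smooth real potential $V_a$ on $\R_s\times\Omega_a$, both independent of $s$, with space-like level sets $s=const$. Either $\Omega_a=\R^3$ {\rm(Case A)}, or $\Omega_a=\{|y|\ge R_a\}$ and the lateral boundary is outgoing space-like {\rm(Case B)}. For large $r=|y|$ we require
\begin{equation}\label{body}
g_a-m\in S(r^{-1}),\quad V_a\in S(r^{-3}),\quad g_a^{-1}(d(s-r),d(s-r))\in l^1S(r^{-1}).
\end{equation}
We set $P_a=\Box_{g_a}+V_a$.
\end{definition}

The last condition is a normalization of the coordinates. It can be arranged for all the metrics in \cite{T}; see Section~\ref{s:coord}.

\begin{definition}\label{d:wle}
A body has weak local energy decay if for all $k$ and $R$ there is $k'$ so that forward solutions of $P_au=f$, with $f$ supported in $|y|\le R$, satisfy
\begin{equation}\label{wle}
\|u\|_{H^k(\R\times\{|y|\le R\})}\lesssim \|f\|_{H^{k'}(\R\times\Omega_a)}.
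\end{equation}
\end{definition}

This is implied by the property of the same name in \cite{T}.

We now put $N$ bodies on trajectories $z_a(t)$. We assume that there are $\delta\in(0,1)$ and velocities $|\bv_a|<1$, \emph{not necessarily distinct}, so that for $a\neq b$ and $j\ge0$
\begin{equation}\label{traj}
|(t\p_t)^j(z_a'-\bv_a)|\lesssim t^{-\delta},\qquad |z_a-z_b|\gtrsim t^\delta,\qquad |(t\p_t)^j(z_a-z_b)|\lesssim |z_a-z_b|.
\end{equation}
The rest coordinates of the body $a$ are
\[
s_a=\gamma_a(t-\bv_a\cdot x),\qquad y_a=B_a(x-z_a(t)),\qquad \gamma_a=(1-|\bv_a|^2)^{-1/2},
\]
where $B_a$ multiplies the component along $\bv_a$ by $\gamma_a$. We set $\rho_a=\la y_a\ra$ and $\rho=(\sum\rho_a^{-2})^{-1/2}\approx\min\rho_a$. The space-time is
$\cM=\{t\ge T_0,\ y_a\in\Omega_a \text{ for all } a\}$, with $T_0$ large.

For a weight $\mu$ on $\cM$ we say that $f\in S(\mu)$ if, for all $j,\alpha,\beta$,
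\[
|(t(\p_t+z_a'\cdot\nabla))^j\nabla^\beta f|\lesssim\mu\rho^{-|\beta|}\ \text{ for } r\le t,\qquad
|\p^\alpha f|\lesssim \mu r^{-|\alpha|}\ \text{ for } r\ge t.
\]
Here $a$ is the nearest body. By \eqref{traj} one may equally use any $a$ with $\rho_a\lesssim\rho$.

\begin{definition}\label{d:system}
A system is a metric $g$ and a real potential $V$ on $\cM$ such that:

(i) $g-m\in S(\rho^{-1})$ and $V\in S(\rho^{-3})$.

(ii) For $\rho_a\le t^{\delta/2}$, in the coordinates $(s_a,y_a)$, we have $g-g_a,\ V-V_a\in S(t^{-\delta})$.

(iii) The restriction of $g^{-1}(d(t-r),d(t-r))$ to $t=r$ belongs to $l^1S(r^{-1})$.

\noindent We set $P=\Box_g+V$.
\end{definition}

Any bodies and any trajectories as in \eqref{traj} give a system by superposition:
\begin{equation}\label{super}
g=m+\sum h_a(y_a),\qquad V=\sum V_a(y_a).
\end{equation}
Here $h_a$ is the matrix of $g_a-m$ after the boost with velocity $\bv_a$, and in $y_a$ the deviation $z_a-\bv_at$ is multiplied by $1-\chi_{>1}(r/t)$. Condition (iii) follows from \eqref{body}, because boosts preserve the light cone and the deviation changes $h_a$ there by a symbol in $S(t^{-1-\delta})$.

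The planes $t=const$ need not be space-like near a moving body. In Section~\ref{s:coord} we construct, in a cone $\cC=\{r\le\Theta t\}$ with $\Theta>1$, a time function $\Phi\approx t$ which equals $s_a$ near the body $a$. We set
\[
E_k[u](\sigma)=\sum_{|\alpha|\le k}\|\p\p^\alpha u\|_{L^2(\Phi=\sigma)}.
\]

\begin{definition}\label{d:tame}
The evolution is tame if there is $A$ so that for each $k$ there is $k'$ with
\[
E_k[u](\sigma)\le c_k(\sigma/\sigma_0)^AE_{k'}[u](\sigma_0),\qquad \sigma\ge\sigma_0\gg1,
\]
for all solutions of $Pu=0$ in $\cC\cap\{\Phi\geq\sigma_0\}$ which vanish near $r=\Theta t$.
\end{definition}

This replaces the forward boundedness of \cite{T}. Growth and loss of derivatives are allowed, but $A$ must not depend on $k$.

We pose the Cauchy data $(u_0,u_1)$ on a space-like graph $\Sigma\subset\cM$ which is a plane $t=const$ outside a compact set, and whose domain of dependence contains $\cM\cap\{t\gg1\}$. For instance, one can extend a level set of $\Phi$. The data are smooth, and all the norms
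\[
\|(u_0,u_1)\|_n=\sum_{|\alpha|\le n}\sup_\Sigma\big(\la r\ra^{3+|\alpha|}|\nabla^\alpha u_0|+\la r\ra^{4+|\alpha|}|\nabla^\alpha u_1|\big)
\]
are finite. Our main result is the following.

\begin{theorem}\label{maint}
Consider a system whose bodies have weak local energy decay and whose evolution is tame. Then there is $n$ so that, in the future of $\Sigma$, solutions of $Pu=0$ satisfy
\begin{equation}\label{pd}
|u|\lesssim\frac{\|(u_0,u_1)\|_n}{\la t+r\ra\la t-r\ra^2},\qquad
|(\p_t+z_a'\cdot\nabla)u|\lesssim\frac{\|(u_0,u_1)\|_n}{\la t+r\ra\la t-r\ra^3},
\end{equation}
where $a$ is the nearest body.
\end{theorem}

For a single stationary body tameness follows from \eqref{wle}, by Lemma~\ref{l:one} below. That case of Theorem~\ref{maint} contains the main theorem of \cite{T}. For several bodies we derive tameness from two geometric conditions.

\medskip
{\bf (E)} \emph{Expansion.} If $\bv_a=\bv_b$, let $d_{ab}(s)$ be the distance between the two trajectories in the inertial frame with this velocity. Then $\liminf_{s\to\infty} s\,d_{ab}'/d_{ab}\ge0$.

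{\bf (R)} \emph{Red shift.} Let $\gamma$ be a future directed, future inextendible, affinely parametrized null geodesic of $g_a$ with energy $-g_a(\dot\gamma,\p_s)\le0$. Then either $\gamma$ reaches the boundary, or $\inf ds(\dot\gamma)=0$.
\medskip

Condition (E) holds if the distances are nondecreasing. Condition (R) is vacuous if $\p_s$ is time-like.

\begin{theorem}\label{t:energy}
Assume (E), and that each body has weak local energy decay and satisfies (R). Then the evolution is tame, and so \eqref{pd} holds.
\end{theorem}

The rate is optimal. Let $G=\delta(t-r)/(4\pi r)$, so that $-\Box G=\delta_0$, and let $r_a=|B_a(x-\bv_at)|$.

\begin{theorem}\label{t:tail}
In Theorem~\ref{maint} assume also that $V=0$, that the data have compact support, and that in a conic neighbourhood of $t=r$
\begin{equation}\label{mass}
g=m+\sum\frac{2M_a}{r_a}(ds_a-dr_a)^2+o(t^{-1}).
\end{equation}
Let $(p_0,\mathbf p)=\sum M_a\gamma_a(1,\bv_a)$. Then there is a linear functional $c$ of the data so that
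\begin{equation}\label{tail}
u=-\frac{2c}{\pi}\,\frac{p_0t-\mathbf p\cdot x}{(t^2-r^2)^2}+o(t^{-3})
\end{equation}
uniformly in $\cM\cap\{r\le\theta_1 t\}$, for each $\theta_1<1$. If $\Sigma$ is late enough, then $c$ is not the zero functional.
\end{theorem}

\begin{corollary}[Price's law]\label{c:kerr}
The bounds \eqref{pd} hold for every system of Kerr black holes with $|\mathfrak a_a|<M_a$ whose trajectories satisfy (E). For their superposition \eqref{super} and compactly supported data the asymptotics \eqref{tail} also hold.
\end{corollary}

For example, \eqref{traj} and (E) hold for $z_a=\bv_at+\mathbf c_at^{2/3}+\mathbf d_a\log t$ whenever the pairs $(\bv_a,\mathbf c_a)$ are distinct. This includes hyperbolic, parabolic and mixed escapes. The exponent $2/3$ can be replaced by any number in $(0,1)$, and subclusters may expand at different rates. We do not know whether (E) or (R) can be removed. Our space-times are not required to solve the Einstein equations, and (i) does not allow a pulse of gravitational radiation of size $1/r$.

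The theorem of \cite{T} has been developed in several directions. Metcalfe-Tataru-Tohaneanu \cite{MTT} allowed time dependent metrics. Other rates of asymptotic flatness were treated by Morgan \cite{Mo}, Morgan-Wunsch \cite{MW} and Looi \cite{Lo}. Leading terms were found by Angelopoulos-Aretakis-Gajic \cite{AAG}, Hintz \cite{H} and Luk-Oh \cite{LO}; for one body at rest, \eqref{tail} is the profile in \cite{H}. All of these results concern coefficients which decay away from a single centre. Several moving potentials with distinct velocities were studied by Chen \cite{Ch} for the wave equation and by Chen-Jendrej \cite{CJ} for the Klein-Gordon equation. Angelopoulos-Kadar \cite{AK} constructed scattering solutions on backgrounds of extremal black holes in hyperbolic motion.

We use a number of known ideas. The vector fields are those of Klainerman \cite{K}, and the alternation between the flat fundamental solution and local estimates comes from \cite{MTT}. Expansions in multiple reflections go back to Ikawa \cite{I}; see also the gluing method of Datchev-Vasy \cite{DV}. Multipliers which follow moving centres appear in Graf \cite{Gr} and in work on multi-solitons such as \cite{CM}. Lemma~\ref{l:red} is a version of the red shift estimate of Dafermos-Rodnianski \cite{DR}, in the microlocal form due to Vasy \cite{V}. A stationary estimate with loss is combined with a top order bound in \cite{DHRT} and \cite{MaS}. The two steps specific to slow separation are Lemma~\ref{l:key}, which gains a power of $t$ at each passage between bodies despite their long range fields, and Lemma~\ref{l:X}, which builds a multiplier from Kirszbraun's theorem.

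The paper is organized as follows. Section~\ref{s:coord} contains the reductions and the estimates for one body. In Sections~\ref{s:vf} and \ref{s:point} we show that tameness and a local energy bound for the system imply \eqref{pd}. Section~\ref{s:le} proves that local energy bound, using the preceding sections in the case of one small body. Theorem~\ref{t:energy} is proved in Section~\ref{s:energy}, and the remaining statements in Section~\ref{s:end}.

\section{The coordinates and the exterior operator}\label{s:coord}

\subsection{Normalization of a body}
In \cite{T} the metric is $m$ plus a spherically symmetric $S(r^{-1})$ term plus an $l^1S(r^{-1})$ term. Hence $g^{-1}(d(t-r),d(t-r))=q(r)$ modulo $l^1S(r^{-1})$, with $q\in S(r^{-1})$ radial. The time $s=t+b(r)$, with $b'=\frac12\chi_{>R}\,q$ and $R$ large, achieves \eqref{body}. The function $s-r$ differs by a bounded amount from $t-r$ in the normalized coordinates of \cite{T}, since both solve the radial eikonal equation up to integrable errors. Property \eqref{wle} is unaffected by these changes.

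\subsection{The time function and a partition of unity}
Fix
\[
\max|\bv_a|<\theta<\theta'<\theta''<1<\Theta'<\Theta<1/\theta .
\]
Then $s_a\approx t$ in $\cC$. List the distinct functions among the $s_a$, and let $\Phi$ be the average of $\min_a\lambda_as_a$ over independent parameters $\lambda_a$. Each has a smooth probability density of mean $1$, supported close to $1$. The function $\Phi$ is smooth, concave and homogeneous of degree one, and $-\nabla^m\Phi$ is uniformly future time-like. On the ray $x=\bv_at$ we have $s_a<s_b$ whenever $\bv_b\ne\bv_a$. So $\Phi=s_a$ in a conic neighbourhood of this ray.

For large $\Phi$ the level sets of $\Phi$ and the lateral boundaries are uniformly space-like for $g$. Extending into the holes and using Hardy's inequality at each centre gives $\|\rho^{-1}u\|_{L^2(\Phi=\sigma)}\lesssim E_0[u](\sigma)$.

Let $\omega_a$ be the partition of unity obtained by normalizing $1-\chi_{>\sqrt N}(\rho_a/\rho)$. In $\cC$ we have $\omega_a\in S(1)$. Moreover $\rho_a\lesssim\rho$ on its support, and $\omega_a=1$ for $\rho_a\ll t^\delta$. Suppose that $b_a(t)$ satisfy $(t\p_t)^jb_a'=O(1)$ and $(t\p_t)^j(b_a-b_{a'})=O(|z_a-z_{a'}|)$. Since $\sum\p\omega_a=0$, it follows that
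\begin{equation}\label{whit}
\p\Big(\sum\omega_ab_a\Big)\in S(1).
\end{equation}
In particular the field
\[
D=\p_t+\bw\cdot\nabla,\qquad \bw=\sum\omega_az_a',
\]
has $\p\bw\in S(t^{-1})$, and it maps $S(\mu)$ to $S(\mu/t)$.

\subsection{Reduction to a source problem}
The past of a point with $r\ge\Theta't$ and $r$ large meets only points with $|x|\approx\rho\approx r$. Rescaling and applying local energy estimates gives $|\p^\alpha u|\lesssim r^{-3-|\alpha|}$ there, which implies \eqref{pd} in this region. This argument applies equally in the coordinates of \cite{T}, which differ from ours by logarithmic symbols.

We multiply $u$ by a cutoff in $r/t$ and a cutoff in $\Phi$. It then suffices to consider the forward solution of
\begin{equation}\label{source}
Pu=f,\qquad f\in S(t^{-5}),
\end{equation}
where $f$ is supported in the union of a fixed compact set and $\{\Theta't\le r<\Theta t\}$, and vanishes unless $\Phi$ is large. From now on all solutions and sources vanish near $r=\Theta t$ and outside $\cC$.

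We need not count derivatives. We will show that the solution map takes one Fr\'echet space into another. Its graph is closed by local well-posedness, so each seminorm of $u$ is bounded by finitely many seminorms of the data.

\subsection{The exterior operator}
On a slab $\{\Phi\in I\}$ we define
\[
\|u\|_{LE}=\sup_j\|\rho^{-\frac12}u\|_{L^2(\rho\approx2^j)},\qquad
\|f\|_{LE^{*,k}}=\sum_{|\alpha|\le k}\sum_j\|\rho^{\frac12}\p^\alpha f\|_{L^2(\rho\approx2^j)},
\]
\[
\|u\|_{LE^{1,k}}=\sup_IE_k[u]+\sum_{|\alpha|\le k}\big(\|\p\p^\alpha u\|_{LE}+\|\rho^{-1}\p^\alpha u\|_{LE}\big).
\]
All intervals have length at least $2$. Let $P_\infty$ be obtained from $P$ by multiplying $g-m$ and $V$ by $\prod\chi_{>R}(|y_a|)$. Define $P_{a,\infty}$ from $P_a$ in the same way. These operators have no holes in their domains. The next lemma is a version with several centres of an estimate of Metcalfe-Tataru \cite{MT}.

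\begin{lemma}\label{l:ext}
If $R$ and $T$ are large and $I=[T,T']\subset[T,8T]$, then for all $k$
\[
\|u\|_{LE^{1,k}(I)}\lesssim E_k[u](T)+\|P_\infty u\|_{LE^{*,k}(I)}.
\]
For $P_{a,\infty}$ the same bound holds uniformly on all intervals.
\end{lemma}

\begin{proof}
Use the coordinates $(s_a,y_a)$, and let $\phi=(\lambda^2+|y_a|^2)^{1/2}$ with $\lambda\ge1$. Then $\nabla^2\phi\ge\lambda^2\phi^{-3}$ and $-\Delta^2\phi=15\lambda^4\phi^{-7}$. In the flat case the multiplier $\nabla\phi\cdot\nabla u+\frac12(\Delta\phi)u$ therefore bounds the integral of $\lambda^{-1}|\nabla u|^2+\lambda^{-3}|u|^2$ over $|y_a|\lesssim\lambda$ by the energy and the source. The multiplier $\lambda^{-1}\chi(y_a/\lambda)u$, with $\chi$ a bump function, adds the time derivative. The energy is bounded using $\p_tu$.

For $P_\infty$ the additional terms in these identities are at most
\[
C\big(\rho^{-2}1_{\rho\gtrsim R}+T^{-\delta}\rho^{-1}\big)\big(|\p u|+\rho^{-1}|u|\big)^2,
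\]
where $T^{-\delta}$ comes from the change of coordinates. Their integral is at most $C(R^{-1}+T^{-\delta}\log T)\|u\|^2_{LE^{1,0}}$. It is absorbed after taking the supremum over $a$ and $\lambda$. This proves the case $k=0$, also with an additional source in $L^1L^2$.

For $k>0$ we commute with $D^j$, $j\le k$. The commutators are $O(T^{-1}E_k)$ in $L^2$ on each slice. Since $D$ is uniformly time-like, $P_\infty$ is an elliptic operator on the slices modulo terms containing $D$, and this recovers all other derivatives. Gronwall's inequality concludes the proof. For $P_{a,\infty}$ there is no change of coordinates, and $D=\p_s$ commutes exactly.
\end{proof}

We fix $R$, also so large that $\p_s$ is time-like for each $g_a$ when $|y|\ge R/2$. We set
\[
K_a=\{y_a\in\Omega_a:\ |y_a|\le8R\},\qquad K=\bigcup K_a,\qquad \kappa=\prod\chi_{>2R}(|y_a|).
\]
Let $P_a^0$ be the restriction of $P_a$ to functions independent of $s$.

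\begin{lemma}\label{l:one}
Suppose the body $a$ has weak local energy decay. For each $k$ there is $k'$ so that, on any interval $I=[s_0,s_1]$,
\begin{equation}\label{one}
\|u\|_{LE^{1,k}(I)}\lesssim E_{k'}[u](s_0)+\|P_au\|_{LE^{*,k'}(I)}.
\end{equation}
Moreover, for smooth $v(y)$ with bounded support,
\begin{equation}\label{zero}
\sum_{|\beta|\le k}\sup\rho_a^{|\beta|}|\nabla^\beta v|\lesssim\sum_{|\beta|\le k'}\sum_j\sup_{\rho_a\approx2^j}\rho_a^{2+|\beta|}|\nabla^\beta P_a^0v|.
\end{equation}
\end{lemma}

\begin{proof}
Extend the data and $P_au$ to $\R^3$, and let $u'$ solve the resulting problem for $P_{a,\infty}$. Then $u-u'$ has zero data, and $P_a(u-u')=(P_{a,\infty}-P_a)u'$ is supported in $|y|\le2R$. Cut off $u-u'$ on the first unit of time, where the local theory applies, and extend the source past $s_1$. Now \eqref{wle} bounds $u$ in $H^{k+2}(I\times K_a)$. Lemma~\ref{l:ext} applied to $\chi_{>2R}u$ gives \eqref{one}.

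Apply \eqref{one} to $\chi(s/\lambda)v(y)$, divide by $\lambda^{1/2}$ and let $\lambda\to\infty$. This bounds the $L^2$ averages of $\nabla^\beta v$ over the dyadic shells by the right side of \eqref{zero}. We conclude by Sobolev embedding for $|y|\le R$, and by rescaled elliptic estimates for $|y|\geq R$.
\end{proof}

\section{Vector field bounds}\label{s:vf}

In this section and the next we assume the hypotheses of Theorem~\ref{maint}. We also assume that there is $\ell$ so that, for large $T$ and $I=[T,2T]$,
\begin{equation}\label{LE}
\|u\|_{LE^{1,0}(I)}\lesssim E_\ell[u](T)+\|Pu\|_{LE^{*,\ell}(I)}+T^{-1}\sup_IE_\ell[u].
\end{equation}
This will be proved in Section~\ref{s:le}. Let $S=t\p_t+x\cdot\nabla$. We use only the following property of the source.

\medskip
{\bf (F1)} All $\p^\alpha S^jf$ are bounded, and $f=0$ in $r\le\theta''t$ after a fixed time.

\begin{proposition}\label{p:vf}
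There is $B\geq 0$ so that, if $f$ satisfies (F1), then the forward solution of $Pu=f$ belongs to $S(t^B)$ in $r\le\theta't$.
\end{proposition}

\begin{proof}
We may assume $A\ge3$. Call a function \emph{moderate} if all its derivatives are $O(t^C)$, with $C$ independent of the order. By tameness and Duhamel's formula, moderate sources have moderate forward solutions.

Let $\beta(u)$ be the infimum of all $b$ with $\|u\|_{LE^{1,0}[T,2T]}\lesssim T^b$, and define $\beta^*(f)$ similarly using $LE^{*,0}$. For moderate functions, interpolation shows that the norms with any index $k$ give the same exponents. We claim that for moderate $f$
\begin{equation}\label{solv}
\beta(u)\le b:=\max(A,\beta^*(f)).
\end{equation}
Split $f$ smoothly into pieces supported in slabs $[T,2T]$, with solutions $u_T$. On its own slab $u_T$ has $E_k\lesssim T^{b+1}$ for all $k$, by Duhamel's formula. Then \eqref{LE} gives $E_0\lesssim T^{b+\e}$, and interpolation gives $E_k\lesssim T^{b+2\e}$. At later times $E_k[u_T](\sigma)\lesssim(\sigma/T)^AT^{b+2\e}$ by tameness. Summing, and applying \eqref{LE} once more, we obtain \eqref{solv}.

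We adapt the scaling field to the trajectories by setting
\[
\tS=S+\bb\cdot\nabla,\qquad \bb=\chi(r/t)\sum\omega_a(tz_a'-z_a).
\]
Here $\chi=1$ near $[0,\max|\bv_a|]$ and $\chi=0$ beyond $\theta$. Where $\rho_a\lesssim\rho$ we have $\tS=t(\p_t+z_a'\cdot\nabla)+S(\rho)\nabla$. Thus in $\cC$ the symbol classes are described by $\tS$ and $\rho\nabla$. Since $\bb\in S(t^{1-\delta})$, \eqref{whit} shows that $\p\bb\in S(\mu)$ with $\mu=\min(1,t^{1-\delta}/\rho)$. Hence $P\tS=(\tS+2)P+Q$, where
\[
Q=\sum_{|\alpha|\le2}(q_\alpha+q'_\alpha)\rho^{|\alpha|-2}\p^\alpha,\qquad q_\alpha\in S(\rho^{-1}),\quad q_\alpha'\in S(\mu),
\]
and the $q_\alpha'$ are supported in $r\le\theta t$. This form is preserved by commutation with $\tS$. So $u_j=\tS^ju$ satisfies
\begin{equation}\label{uj}
Pu_j=f_j=(\tS+2)^jf+\sum_{i<j}Q_{ij}u_i .
\end{equation}

We have $\p_t=t^{-1}\tS-t^{-1}(x+\bb)\cdot\nabla$. After this substitution $P$ becomes a uniformly elliptic spatial operator, modulo terms containing $\tS$, in the region $r\le\theta''t$, $\rho\gg1$. For any $v$ we therefore have, in $L^2$ on balls of radius comparable to $\rho$,
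\[
\|\p^2v\|\lesssim\|Pv\|+t^{-1}\|\p\tS v\|+\rho^{-1}\|\p v\|+\rho^{-2}\|v\|,
\]
with slightly larger balls on the right. Since $\mu\le1$ and $\mu\rho/t\le t^{-\delta}$, for moderate $v$ this gives
\[
\beta^*(Qv)\le\max\big(\beta(v),\ \beta^*(Pv),\ \beta(\tS v)-\delta\big).
\]

All $u_j$ and $f_j$ are moderate. Suppose that $\beta(u_i),\beta^*(f_i)\le A$ for $i<j$. Then $\beta^*(f_j)\le\max(A,\beta(u_j)-\delta)$, and \eqref{solv} forces $\beta(u_j),\beta^*(f_j)\le A$. By induction and Sobolev embedding, $\p^\alpha u_j=O(t^{A+2})$ for all $\alpha$ and $j$.

This proves the symbol bounds for bounded $\rho$. For large $\rho$, multiply \eqref{uj} by $\rho^2$ and use the same substitution. We obtain an elliptic equation for $u_j$ in the derivatives $\rho\nabla$. Its right side contains at most one such derivative of any $u_i$, except for second derivatives of $u_i$ with $i<j$. Interior regularity, with induction first on the order and then on $j$, bounds all $(\rho\nabla)^\beta u_j$ by $t^{A+2}$ in $r\le\theta't$.
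\end{proof}

\section{From polynomial to sharp pointwise bounds}\label{s:point}

Let $Z$ range over $\p$, $S$, the rotations and the boosts $t\p_i+x_i\p_t$. Recall that $\la t-r\ra|\p v|\lesssim\sum|Zv|$. For $\eta\le2$ we say that $u\in\cA_\eta$ if $u\in S(t^{-1-\eta})$ in $r\le\theta't$ and, in $r\ge\theta t$,
\[
|Z^\alpha u|\lesssim\mu_\eta:=\begin{cases}t^{-1}\la t-r\ra^{-\eta}&r\le t,\\ t^{-1}\la t-r\ra^{-2}&r\ge t.\end{cases}
\]
The bounds \eqref{pd} follow from $u\in\cA_2$.

Let $L=P-\Box$. In $\theta t\le r\le\Theta t$ we write $\p_i=-(x_i/t)\p_t+t^{-1}(t\p_i+x_i\p_t)$ and obtain
\begin{equation}\label{Lform}
L=q\p_t^2+S(t^{-2})\p Z^{\le1}+S(t^{-3}).
\end{equation}
Here $q\in S(t^{-1})$ is $g^{-1}-m^{-1}$ evaluated twice on $dt-t^{-1}x\cdot dx$. By condition (iii) and Taylor's formula,
\begin{equation}\label{q}
|Z^\alpha q|\lesssim\varepsilon(t)t^{-1}+\la t-r\ra t^{-2},\qquad\int^\infty\varepsilon(t)\frac{dt}t<\infty.
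\end{equation}
We may take $\varepsilon\ge t^{-1/2}$ bounded, comparable at comparable times, and independent of $\alpha$. The same bound holds for $g^{-1}(d(t-r),d(t-r))$. Fix a cutoff $\psi(r/t)$ which vanishes for $r\le\theta t$ and equals $1$ for $r\ge\theta't$.

\subsection{The region near the cone}
For $U\ge1$ let $W_U(\lambda)$ be smooth and nonincreasing, with $|W_U'|\lesssim W_U/\la\lambda\ra$ and
\[
W_U\approx U^5\ \ (\lambda\le-U),\quad W_U\approx U^{-1}\la\lambda\ra^6\ \ (-U\le\lambda\le0),\quad W_U\approx U^{-1}\la\lambda\ra^{-2B-6}\ \ (\lambda\ge0).
\]
We evaluate it at $\lambda=t-r$. The second property of the source that we use is

\medskip
{\bf (F2)} $\sup_U\int\|W_U^{1/2}Z^\alpha(\psi f)\|_{L^2_x}\,dt<\infty$ for all $\alpha$.
\medskip

\noindent It holds for \eqref{source}, where the integrand is $O(t^{-7/2}\min(U^{-1/2}t^3,U^{5/2}))$.

\begin{lemma}\label{l:cone}
If $f$ satisfies (F1) and (F2), then $u\in\cA_{-B-4}$.
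\end{lemma}

\begin{proof}
Let $v=\psi u$. By Proposition~\ref{p:vf}, $Pv$ satisfies the bound in (F2). Commuting $Z$ with \eqref{Lform} gives operators of the same form, with $\p^2$ in place of $\p_t^2$. By \eqref{q} it follows that
\[
|PZ^\alpha v|\lesssim\sum_{|\beta|\le|\alpha|}\Big(|Z^\beta Pv|+\frac{\varepsilon(t)}t\big(|\p Z^\beta v|+t^{-1}|Z^\beta v|\big)\Big).
\]

We use the multiplier $W_U\p_t$. The deformation tensor of $\p_t$ is $O(t^{-2})$. The vector $-\nabla^g(t-r)$ becomes future causal after adding $C(\varepsilon t^{-1}+\la t-r\ra t^{-2})\p_t$. So the term containing $W_U'$ has the favourable sign, up to an error $O(\varepsilon t^{-1})W_U|\p Z^\alpha v|^2$. Hardy's inequality holds with the weight $W_U$, which is nondecreasing in $r$. Gronwall's inequality now bounds $\|W_U^{1/2}\p Z^\alpha v\|_{L^2_x}$ uniformly in $t$ and $U$.

The Klainerman-Sobolev inequality, localized to dyadic ranges of $\la t-r\ra$, gives
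\[
|\p Z^\alpha v|\lesssim t^{-1}\la t-r\ra^{-1/2}W_U^{-1/2}.
\]
Choose $U=\la t-r\ra$ for $r\ge t$ and $U=1$ for $r\le t$, and integrate inward from $r=\Theta t$.
\end{proof}

\subsection{The iteration}
Set $\gamma=\delta/8$ and $\eta'=\min(\eta+\gamma,2)$. From now on $U=t-r$.

\begin{lemma}\label{l:flat}
If $u\in\cA_\eta$, then $|Z^\alpha (G*L(\psi u))|\lesssim t^{-1}U^{-\eta'}$ for $U\ge1$.
\end{lemma}

\begin{proof}
Applying the formula for $\p_i$ once more in \eqref{Lform} and commuting, we can write
\begin{equation}\label{div}
L(\psi u)=\p_t^2F_2+\p_tF_1+F_0,
\end{equation}
\[
|Z^\alpha F_2|\lesssim(\varepsilon t^{-1}+\la t-r\ra t^{-2})\mu_\eta,\qquad|Z^\alpha F_1|\lesssim t^{-2}\mu_\eta,\qquad|Z^\alpha F_0|\lesssim t^{-3}\mu_\eta .
\]
Put $\xi=t'+r'$ and $\lambda=t'-r'$. Positivity of $G$ and the formula for radial solutions give
\begin{equation}\label{rad}
|G*F|(t,x)\lesssim\frac1r\int_U^{t+r}\int_{-\xi}^U r'\sup_{|x'|=r'}|F(t',x')|\,d\lambda\,d\xi .
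\end{equation}
On the supports $\xi\approx t'\approx r'$. We have
\[
\int_{-\xi}^Ut'\mu_\eta\,d\lambda\lesssim U^{2-\eta'},\qquad\int_{-\xi}^U\la\lambda\ra t'\mu_\eta\,d\lambda\lesssim U^{3-\eta'}+\log(2+\xi).
\]
So for $Z^\alpha F_j$ the inner integral in \eqref{rad} is $O(U^{2-\eta'}\xi^{j-3})$ if $j=0,1$. If $j=2$ it is $O(U^{2-\eta'})(\varepsilon(\xi)\xi^{-1}+(U+\log(2+\xi))\xi^{-2})$. Treating $r\ge t/2$ and $r\le t/2$ separately, we get
\[
|Z^\alpha(G*F_j)|\lesssim t^{-1}U^{j-\eta'}.
\]
Each of the $j$ time derivatives in \eqref{div} gains a factor $U^{-1}$.
\end{proof}

The last property of the source is

\medskip
{\bf (F3)} $|Z^\alpha(G*(\psi f))|\lesssim t^{-1}U^{-2}$ for $U\ge1$ and all $\alpha$.
\medskip

\noindent For \eqref{source} it follows from \eqref{rad}, since the inner integral is $O(\xi^{-3})$.

\begin{proposition}\label{p:point}
If $f$ satisfies (F1), (F2) and (F3), then $u\in\cA_2$. If also $V=0$, then in each cone $r\le\theta_1t$ with $\theta_1<1$
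\begin{equation}\label{uflat}
u=u^\flat+O(t^{-3-\gamma}),\qquad u^\flat=G*(L(\psi u)-\psi f).
\end{equation}
\end{proposition}

\begin{proof}
By Lemma~\ref{l:cone}, the first claim follows if $u\in\cA_\eta$ implies $u\in\cA_{\eta'}$. Only the region $U\gg1$ needs attention. There $u^\flat$ satisfies the desired bounds, by Lemma~\ref{l:flat} and (F3). We have
\[
\kappa u-u^\flat=G*F_{in},\qquad F_{in}=L((\kappa-\psi)u)-[P,\kappa]u-(\kappa-\psi)f.
\]
The function $F_{in}$ is supported in $r\le\theta't$ and is $O(\rho^{-3}t^{-1-\eta})$. The backward cone from $(t,x)$ meets its support only where $t'\approx U$. Therefore
\[
|G*F_{in}|\lesssim U^{-1-\eta}\int_{|x'|\lesssim U}\frac{dx'}{\rho(t-|x-x'|,x')^3\,|x-x'|}\lesssim\frac{U^{-1-\eta}\log U}{\rho(t,x)}.
\]
To see the last step, note that where $|x-x'|\ll\rho(t,x)$ the two values of $\rho$ are comparable. Elsewhere $|x-x'|^{-1}\lesssim\rho(t,x)^{-1}$, and we use that the maps $x'\mapsto x'-z_a(t-|x-x'|)$ are bi-Lipschitz.

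All the derivatives in the definition of $\cA_\eta$, applied to $\kappa u-u^\flat$, are $O(t^{-1}U^{-\eta})$. We interpolate with the last bound. In the interior we use boxes of size $t\times\rho^3$ in the variables $(t,x-z_a)$. Near the cone we use boxes of size $U\times t\times1$ in $(t-r,t,x/r)$. It follows that all these derivatives are
\begin{equation}\label{gain}
O(\rho^{-1}U^{-1-\eta+\e}),\qquad\e>0 .
\end{equation}
This is sufficient when $\rho\gtrsim t^{2\gamma}$.

In the region $\rho_a\lesssim t^{2\gamma}$ let $v=u-u^\flat$. For large $t$ we have $Pv=-Lu^\flat$ there. By condition (ii), and since $\p_{s_a}$ gains a factor $t^{-1}$,
\[
P_a^0v=-Lu^\flat+S(t^{-1-\eta-\delta}),\qquad Lu^\flat\in S(\rho^{-3}t^{-1-\eta'}).
\]
We apply \eqref{zero} at fixed $s=s_a$ to $(s\p_s)^jv$, cut off at $|y_a|\approx s^{2\gamma}$. The term $Lu^\flat$ contributes $O(t^{-1-\eta'})$, since $\sum2^{-j}$ converges. The second term contributes $O(t^{-1-\eta-\delta+4\gamma})$. By \eqref{gain}, the commutator with the cutoff contributes $O(t^{-1-\eta-2\gamma+\e})$. Thus $u\in\cA_{\eta'}$.

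If $V=0$ we repeat this step with $\eta=2$. Now $L$ has no term of order zero, so $Lu^\flat\in S(\rho^{-2}t^{-4})$, and \eqref{uflat} follows.
\end{proof}

The operator $P_{a,\infty}$ is itself a system, with one body at rest. By Lemma~\ref{l:ext} it has weak local energy decay, is tame, and satisfies \eqref{LE}. Hence Proposition~\ref{p:point} holds for it with no further assumptions.

\section{The interaction of the bodies and local energy decay}\label{s:le}

We first show that a wave emitted by one body is small when it reaches the others. The idea is to discard the few directions which point at another body, and to correct the phase along the remaining rays. Inverses denote forward solution operators, and $P_{a,\infty}$ acts in the coordinates $(s_a,y_a)$.

\begin{lemma}\label{l:key}
There is $c_0>0$ with the following property. Let $T$ be large, let $I=[T,2T]$, and let $F$ be supported in $|y_a|\le4R$, $s_a\ge T+1$. For each $k$ there is $k'$ so that
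\[
\|P_\infty^{-1}F-P_{a,\infty}^{-1}F\|_{H^k(I\times K_a)}+\sum_{b\ne a}\|P_\infty^{-1}F\|_{H^k(I\times K_b)}\lesssim T^{-c_0}\|F\|_{H^{k'}(I\times K_a)} .
\]
\end{lemma}

\begin{proof}
Extend $F$ slightly past $2T$, and write $F=\sum F_n$ with $F_n$ supported in $|s_a-n|\le1$. We construct an approximate solution for each $F_n$, normalized so that $\|F_n\|_{H^{k'}}=1$. There are two parameters: $\nu$ is a small power of $T$, and $\lambda$ is a large power of $\nu$. All pointwise bounds below also hold after applying $\p^\alpha$, $|\alpha|\le k$. The exponents $C$ do not depend on $k$.

Let $(s,y)$ be the inertial coordinates with velocity $\bv_a$ and origin at the point $s_a=n$, $y_a=0$. In this proof $r=|y|$ and $\omega=y/r$. For $|s|+r\lesssim\lambda$ these coordinates differ from $(s_a-n,y_a)$ by $O(\lambda T^{-\delta})$. If $P_{a,\infty}$ and $F_n$ are transplanted to $(s,y)$, then in this region they differ from $P_\infty$ and the original $F_n$ by the same amount. We measure errors on $s\lesssim T$ in the norm
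\[
\|e\|_*=\|\la s\ra^{1/2}\la s-r\ra^{3/4}e\|_{L^2}.
\]

\emph{Step 1: removing the tail.} Let $v_n=P_{a,\infty}^{-1}F_n$. By the last paragraph of Section~\ref{s:point}, $v_n$ obeys the $\cA_2$ bounds, to any fixed order if $k'$ is large. Set
\[
v=\chi\Big(\frac{s-\sqrt{\nu^2+r^2}}{\nu}\Big)v_n(s,y),
\]
where $\chi=1$ on $[-2,2]$ and $\chi=0$ outside $[-3,3]$. Then $v$ is supported in $|s-r|\le4\nu$. For $r\gg\nu$,
\begin{equation}\label{good}
|v|\lesssim r^{-1}\la s-r\ra^{-2},\qquad|(\p_i+\omega_i\p_s)v|\lesssim r^{-2}.
\end{equation}
The error $P_{a,\infty}v-F_n$ is supported where $|s-r|\approx\nu$ and $s\gtrsim\nu$. It is $O(\nu^{-3}s^{-1}\la r\ra^{-1})$. For $s\gg\nu$ this holds because the leading term of the commutator is $\nu^{-1}\chi'(\p_s+\p_r+r^{-1})v_n$. Its $*$ norm is $O(\nu^{-7/4}\log T)$.

\emph{Step 2: the bad directions.} The trajectory of a body $b\ne a$ meets the cone $s=r$ at one point $(r_b,r_b\omega^b)$. Its speed is bounded away from $1$. So its distance at time $r$ from the point $r\omega$ is $\gtrsim|r-r_b|$, and it is also at least $|r\omega-r_b\omega^b|-|r-r_b|$. This distance is therefore $\gtrsim r|\omega-\omega^b|$.

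Call $\omega$ good if $|\omega-\omega^b|\ge\nu^{-1}$ for all $b\neq a$. If $\lambda\gg\nu^3$, then
\begin{equation}\label{far}
\rho\gtrsim r/\nu\qquad\text{for $\omega$ good},\quad r\ge\lambda,\quad|s-r|\le\nu^2 .
\end{equation}
Choose $\beta(\omega)$, smooth on the scale $\nu^{-1}$, equal to $1$ near the set of bad directions, and with support of measure $O(\nu^{-2})$. Set $\vartheta=1-\chi_{>\lambda}(r)\beta(\omega)$.

\emph{Step 3: the phase.} Let $q_0(y)$ be the difference of the inverse metrics of $P_\infty$ and $P_{a,\infty}$, evaluated twice on $d(s-r)$ at the point $(r,y)$. On the support of $\vartheta$ define $\phi(y)$ by
\[
\p_r\phi=-\tfrac12\chi_{>2\lambda}(r)\,q_0,\qquad\phi=0\ \text{ for }r\le2\lambda .
\]
By \eqref{far}, $|\nabla^j\phi|\lesssim\nu(\nu/r)^j\log T$. Our approximate solution is
\[
\tilde v_n=\vartheta(y)\,v(s-\phi(y),y).
\]

For $r\ge\lambda$ we compute in the coordinates $s'=s-\phi$ and $y$. On the support of $\tilde v_n$, the coefficients of order $j$ of $P_\infty-P_{a,\infty}$ are $O(\nu^Cr^{j-3})$. The principal coefficient, evaluated twice on $d(s'-r)$, equals
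\[
q_0+2\p_r\phi+O(\nu^Cr^{-2}).
\]
The first two terms cancel for $r\ge4\lambda$, and they are $O(\lambda T^{-\delta})$ otherwise. By \eqref{good}, for $r\ge4\lambda$ we get $(P_\infty-P_{a,\infty})v=O(\nu^Cr^{-3})$.

The commutator with $\vartheta$ is also $O(\nu^Cr^{-3})$, except for the flat term $2\p_r\vartheta\,\p_rv$. That term is supported in $r\approx\lambda$ and is $O(\beta(\omega)\lambda^{-2}\la s-r\ra^{-2})$, so its $*$ norm is $O(\nu^{-1})$. The shift by $\phi$ increases the norm of the error from Step 1 by at most $\log T$. Altogether, $e_n=P_\infty\tilde v_n-F_n$ satisfies
\[
\|e_n\|_*\lesssim\nu^{-1}+\nu^C\lambda^{-1}+\lambda^CT^{-\delta}.
\]
We choose $\lambda=\nu^{C+4}$, and then $\nu$ a small enough power of $T$, so that the right side is $O(\nu^{-1})$ and $\lambda\ll T^{\delta/2}$.

\emph{Step 4: summation.} We undo the normalization. Let $U_n$ denote the function $s-r$ attached to $F_n$. At a fixed point $U_n-U_{n+1}\approx1$, since the trajectory is uniformly time-like. Hence $\sum_n\la U_n\ra^{-3/2}\lesssim1$. Also $\rho\lesssim\la s\ra$ on the support of $e_n$. The Cauchy-Schwarz inequality gives
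\[
\Big\|\sum e_n\Big\|_{LE^{*,k}}^2\lesssim\log T\sum_n\sum_{|\alpha|\le k}\|\p^\alpha e_n\|_*^2\lesssim\nu^{-2}\log T\,\|F\|^2_{H^{k'}} .
\]
By Lemma~\ref{l:ext} on $[T/2,2T]$, the same bound holds for $P_\infty^{-1}F-\sum\tilde v_n$ in $LE^{1,k}$.

Each $\tilde v_n$ vanishes on $I\times K_b$ for $b\ne a$, by \eqref{far} and because $\lambda\ll T^\delta$. On $I\times K_a$ the normalized $\tilde v_n$ differs from $v_n(s_a-n,y_a)$ by
\[
O(\nu T^{-\delta})1_{|s|\lesssim\nu}+O(s^{-3})1_{s\ge\nu}.
\]
This has integral $O(\nu^{-1})$ in $s$, so Young's inequality completes the proof.
\end{proof}

\begin{proposition}\label{p:le}
If all bodies have weak local energy decay, then \eqref{LE} holds.
\end{proposition}

\begin{proof}
Let $f=Pu$, and let $\cB$ denote $E_{j}[u](T)+\|f\|_{LE^{*,j}}$, where $j$ may increase from line to line. On $[T,T+2]$ the solution is controlled by $\cB$.

We have $P_\infty(\kappa u)=\kappa f+[P,\kappa]u$. Let $F_a$ be the part of $\chi_{>1}(\Phi-T)[P,\kappa]u$ near the body $a$. By Lemma~\ref{l:ext},
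\[
\Big\|\kappa u-\sum_b P_\infty^{-1}F_b\Big\|_{LE^{1,k}}\lesssim\cB .
\]
With $u_a=P_{a,\infty}^{-1}F_a$, Lemma~\ref{l:key} then yields
\begin{equation}\label{match}
\|\kappa u-u_a\|_{H^k(I\times K_a)}\lesssim\cB+T^{-c_0}\|u\|_{H^j(I\times K)} .
\end{equation}

Let $\tilde u=\chi_{>1}(s_a-T)u$ and $\chi=1-\chi_{>4R}(|y_a|)$. On the stationary space-time of the body $a$ consider $v=\chi\tilde u+(1-\chi)u_a$. Since $(1-\chi)F_a=0$,
\[
P_av=\chi P_a\tilde u+[P_a,\chi](\tilde u-u_a).
\]
This is supported in $K_a$. It is bounded in $H^{k-1}$ by the right side of \eqref{match}, because $\kappa=1$ on the support of $\nabla\chi$, and $P_a-P=O(T^{-\delta})$ on $K_a$. We may assume $c_0\le\delta$. For $k$ large, \eqref{wle} bounds $u$ in $H^2$ on $I\times\{|y_a|\le4R\}$. Together with Lemma~\ref{l:ext} for $\kappa u$, this gives
\[
\|u\|_{LE^{1,0}}\lesssim\cB+T^{-c_0}\|u\|_{H^j(I\times K)} .
\]
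For large $\ell$, interpolation bounds the last term by $T^{-c_0/2}\|u\|_{L^2(I\times K)}+T^{-2}\|u\|_{H^\ell(I\times K)}$. The first of these is absorbed, and the second is $O(T^{-1}\sup_IE_\ell)$.
\end{proof}

Propositions~\ref{p:point} and \ref{p:le} prove Theorem~\ref{maint}. Note that tameness of $P$ was not used in this section.

\section{Energy estimates}\label{s:energy}

Here we prove Theorem~\ref{t:energy}. We may assume that $u$ is real.

\subsection{The multiplier}

\begin{lemma}\label{l:X}
Assume (E), and let $\eta>0$. For large $t$ there is a vector field $X$ in $\cC$, equal to $\p_{s_a}$ for $\rho_a\ll t^\gamma$, with
\[
X+\nabla^m\Phi=o(1),\qquad\p X=O(t^{-1}),\qquad\p^\alpha X=o(t^{-1})\quad(|\alpha|\ge2).
\]
Its deformation tensor $\pi=\frac12\cL_Xg$ satisfies $\pi\ge-\eta/t$ as a quadratic form, $\pi=O(t^{-1})$, and $\p^\alpha\pi=o(t^{-1})$ for $|\alpha|\ge1$. Moreover $\pi=o(t^{-1})$ for $\rho\ll t^\gamma$, and $\rho\,\p^\alpha(XV)=o(t^{-1})$ for all $\alpha$.
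\end{lemma}

\begin{proof}
Consider the cluster of all bodies with a given limiting velocity. Let $(s,y)$ be its inertial frame, and $y=\zeta_a(s)$ the trajectories. In a small cone $|y|\le cs$ we have $-\nabla^m\Phi=\p_s$ and
\[
D/(Ds)=\p_s+\bw_0\cdot\nabla_y,\qquad\bw_0\in S(s^{-\delta}),\quad\p\bw_0\in S(s^{-1}).
\]
This field equals $\p_{s_a}$ for $\rho_a\ll s^\delta$. It follows that $\nabla\bw_0=o(s^{-1})$ unless $s^{2\gamma}\le\rho\le s^{1-2\gamma}$. We correct $\bw_0$ in this range.

Fix a large time $s_0$ and a small $\tau>0$. At time $s_0$ we have $s_0|\zeta_a'-\zeta_b'|\le C|\zeta_a-\zeta_b|$, and by (E),
\[
s_0(\zeta_a'-\zeta_b')\cdot(\zeta_a-\zeta_b)\ge-o(1)|\zeta_a-\zeta_b|^2 .
\]
So the map $\zeta_a\mapsto\zeta_a-\tau s_0\zeta_a'$ has Lipschitz constant at most $1+C^2\tau^2$. By Kirszbraun's theorem it extends to a map $\Psi:\R^3\to\R^3$ with the same constant. The field $\bw_1=(y-\Psi(y))/(\tau s_0)$ agrees with $\bw_0$ at the points $\zeta_a$, and
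\[
|\nabla\bw_1|\lesssim(\tau s_0)^{-1},\qquad\operatorname{sym}\nabla\bw_1\ge-C^2\tau/s_0 .
\]

In particular $|\bw_1-\bw_0|\lesssim_\tau\rho/s_0$. Multiply this difference by $\chi(\log\rho/\log s_0)$, where $0\le\chi\le1$ equals $1$ on $[2\gamma,1-2\gamma]$ and is supported in $(\gamma,1-\gamma)$. The derivative of the cutoff contributes $O_\tau((s_0\log s_0)^{-1})$. Then mollify on the scale $s_0^{\gamma/2}$, and call the result $\bb$. It vanishes for $\rho\ll s_0^\gamma$. It satisfies $\bb=o(1)$ and $\nabla\bb=O_\tau(s_0^{-1})$, and its higher derivatives are $o(s_0^{-1})$. Mollification changes $\nabla\bw_0$ by $o(s_0^{-1})$, so
\begin{equation}\label{mono}
\operatorname{sym}\nabla(\bw_0+\bb)\ge-2C^2\tau/s_0 .
\end{equation}

Extend $\bb$ to be constant along $D$. Along this flow $\nabla\bw_0$ and $\nabla\bb$ change at the rate $O_\tau(s^{-2})$. Hence all the above bounds persist for $|s-s_0|\le c_\tau s_0$, with $3$ in place of $2$ in \eqref{mono}. We patch these fields by a partition of unity in $\log s$. Since $\bw_0$ and $\bb$ are $o(1)$, we have $\p_s(\bw_0+\bb)=o(s^{-1})$.

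Let $X$ be $-\nabla^m\Phi$ plus the sum over the clusters of $(\bw_0+\bb)\cdot\nabla_y$, each multiplied by a conic cutoff. By \eqref{mono} and the concavity of $\Phi$, we have $\frac12\cL_Xm\ge-\eta/(2t)$ if $\tau$ is small. Where $X=\p_{s_a}$, the claims about $\pi$ and $XV$ follow from condition (ii). Elsewhere $\rho\gtrsim t^\gamma$, and $X$ is a multiple of $D$ up to $O(\rho/t)\nabla$. There $\cL_X(g-m)=O(t^{-1}\rho^{-1})$ and $XV=O(t^{-1}\rho^{-3})$, together with their derivatives.
\end{proof}

\subsection{Frequencies of small or negative energy}
Fix a body, and use its coordinates $(s,y)$ with dual variables $\xi$. Let $e=-\xi_0$ be the energy. Let $H$ be the Hamilton field of $g_a$ on the future null cone, normalized by $Hs=1$. We first construct a symbol $\mu(y,\xi)\approx|\xi|$, homogeneous of degree one, and $\e_0>0$ so that
\begin{equation}\label{lyap}
H\mu\le-c\mu\qquad\text{where }e\le2\e_0\mu .
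\end{equation}

In Case B we extend $g_a$ slightly into the hole, and slow down $H$ there so that it stops at the new boundary. The null directions with $e\le0$ then form a compact forward invariant set. Let $h=H\log|\xi|$ over $\Omega_a$, extended smoothly so that $h=-1$ near the new boundary. By (R), along every orbit in this set $\int_0^sh<-1$ for some $s$. By compactness and iteration there is one $s_*$ with $\int_0^{s_*}h<0$ on all these orbits. The function $\phi=\int_0^{s_*}(1-s/s_*)h\,ds$ satisfies $h+H\phi=s_*^{-1}\int_0^{s_*}h$ over $\Omega_a$. So we take $\mu=e^\phi|\xi|$ near this set, and \eqref{lyap} follows by continuity. If the set is empty we take $\mu=|\xi|$. For small $\e_0$ the region in \eqref{lyap} lies over $|y|<R$.

Let $\cL$ be the union, over the bodies in Case B, of the layers $R_a\le|y_a|\le R_a+3\delta_0$. We choose $\delta_0$ so small that $|y_a|$ is a decreasing time function there, and past directed causal curves leave the layer within time $1$.

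\begin{lemma}\label{l:red}
Let $T$ be large, $I=[T,\sigma]$ and $Pu=0$. There is an operator $\Pi_a$ of order zero, with symbol bounds independent of $I$, such that
\[
\|\Pi_au\|_{H^{k+1}}\lesssim E_k[u](T)+\|u\|_{H^1(I\times K_a)}.
\]
Its symbol equals $1$ near the large future null covectors with $e\le\e_0\mu$ over $T+1\le s\le\sigma-1$, and over $|y|\ge R_a+\delta_0$ in Case B.
\end{lemma}

\begin{proof}
Let $p=g^{-1}(\xi,\xi)$. By condition (ii), for large $T$ the inequality \eqref{lyap} persists, with a smaller $c$, for the normalized Hamilton field of $g$ in a fixed conic neighbourhood of the future null cone. Also $He=o(\mu)$. Hence $H(e/\mu)>0$ where $\e_0\mu\le e\le2\e_0\mu$. In this neighbourhood consider symbols
\[
a_n=\zeta_0(s)\zeta_1(s)\zeta_2(|y|)\zeta_3(e/\mu)\zeta_4(p/|\xi|^2)\mu^n,\qquad n\ge\tfrac12 .
\]
Here $\zeta_0$ increases from $0$ to $1$ in $(T,T+1)$, and $\zeta_2$ does so in $(R_a,R_a+\delta_0)$; in Case A we take $\zeta_2=1$. The cutoffs $\zeta_1$ and $\zeta_3$ decrease from $1$ to $0$ in $(\sigma-1,\sigma)$ and $(\e_0,2\e_0)$ respectively, and $\zeta_4=1$ near $0$.

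In $H_pa_n^2$ the derivatives of $\zeta_1,\zeta_2,\zeta_3$ are nonpositive, and the derivative of $\mu^{2n}$ contributes at most $-c|\xi|a_n^2$. The term with $\zeta_0'$ lies over the first unit of time. The term with $\zeta_4'$ is a multiple of $p$.

Let $A_n$ quantize $a_n$, with kernel close to the diagonal. Since $P$ is symmetric, $\la[P,A_n^*A_n]u,u\ra=0$. For $n\le k+\frac12$ the sharp G{\aa}rding inequality gives
\[
\|A_nu\|_{H^{1/2}}\lesssim E_k[u](T)+\|A_{n-1/2}u\|_{H^{1/2}}+\|u\|_{L^2(I\times K_a)},
\]
provided the cutoffs in $a_{n-1/2}$ equal $1$ near the supports of those in $a_n$. We iterate from $n=k+\frac12$ down to $n=\frac12$, where the left side is bounded by the $H^1$ norm. Finally we let $\Pi_a$ have the symbol $\mu^{-n}a_n$ with $n=k+1$, whose support lies in the elliptic set of $A_{k+1/2}$.
\end{proof}

\subsection{The top order bound}

\begin{proposition}\label{p:top}
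For each $k\ge1$ there is $C_k$ with the following property. For every $\Lambda\ge2$ and all $T\ge T(k,\Lambda)$, solutions of $Pu=0$ satisfy
\begin{equation}\label{top}
\sup_{[T,\Lambda T]}E_k[u]\le C_k\big(E_k[u](T)+\|u\|_{LE^{1,0}[T,\Lambda T]}\big).
\end{equation}
\end{proposition}

\begin{proof}
Denote the left side by $\cE$ and the bracket by $\cB$. Implicit constants depend on $k$, but not on $\Lambda$ or $\eta$ once $T$ is large. By the local theory it suffices to bound $E_k(\sigma)$ for $T+10\le\sigma\le\Lambda T$. Let $I=[T,\sigma]$.

Take $X$ from Lemma~\ref{l:X} and let $v=X^ku$. The principal part of $[\Box_g,X]$ is $2\pi^{\alpha\beta}\p_\alpha\p_\beta$. Hence on each slice
\[
Pv=2k\,\pi^{\alpha\beta}\p_\alpha\p_\beta X^{k-1}u+o(t^{-1})\,O_{L^2}(E_k).
\]
Let $Q=dv\otimes dv-\frac12g\,g^{-1}(dv,dv)$ and $J=Q(X,\cdot)+\frac12Vv^2g(X,\cdot)$. Then
\[
\operatorname{div}J=Pv\,Xv+\pi^{\alpha\beta}\p_\alpha v\p_\beta v-\tfrac12(\operatorname{tr}\pi)\,g^{-1}(dv,dv)+\tfrac12\operatorname{div}(VX)v^2 .
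\]

We integrate against $\chi=\chi_0\chi_1\chi_2$. Here $\chi_0(\Phi)$ increases from $0$ to $1$ in $[T+1,T+2]$, and $\chi_1(\Phi)$ decreases from $1$ to $0$ in $[\sigma-2,\sigma-1]$. The function $\chi_2$ increases from $0$ to $1$ in $R_a+\delta_0\le|y_a|\le R_a+2\delta_0$ for each hole. We choose them so that they and the absolute values of their derivatives are squares of smooth functions.

Two integrations by parts turn the first term of $\operatorname{div}J$ into $2k\pi^{\alpha\beta}\p_\alpha v\p_\beta v$. One integration by parts turns the third into $\frac12(\operatorname{tr}\pi)v\Box_gv$. Apart from the quadratic form in $\pi$, every resulting term is bounded on each slice by $o(t^{-1})\cE^2$, or by $O(t^{-1})\cE^2$ on the two unit slabs. Since $\pi\ge-\eta/t$,
\[
-\int\chi\operatorname{div}J\lesssim\omega^2\cE^2,\qquad\omega^2=\eta\log\Lambda+o(1),
\]
where $o(1)\to0$ as $T\to\infty$. The left side equals $\int J(\nabla^g\chi)$.

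Set $b_1^2=-\chi_1'\chi_2$ and $b_2^2=\chi_0\chi_1\chi_2'$. The vectors $Y_1=-\nabla^g\Phi$ and $Y_2=\nabla^g|y_a|$ are uniformly future time-like on the supports of $b_1$ and $b_2$ respectively. With
\[
\cH=\sup_IE_{k-1}+\|u\|_{H^k(I\times\cL)}
\]
we have shown that
\begin{equation}\label{flux}
\sum_{i=1,2}\int b_i^2\,Q(X,Y_i)\lesssim\cB^2+\cH^2+\omega^2\cE^2 .
\end{equation}

On the null cone, the symbol of $Q(X,Y_i)$ as a quadratic form in $u$ is $(X\cdot\xi)^{2k+1}(Y_i\cdot\xi)$. It is $\gtrsim|\xi|^{2k+2}$, except near a body at those $\xi$ for which $\xi$ or $-\xi$ is a future covector with $e\le\e_0\mu$. So it becomes positive and elliptic after adding large multiples of $p^2|\xi|^{2k-2}$ and $|\xi|^{2k+2}|\Pi_a(\pm\xi)|^2$. We apply G{\aa}rding's inequality to $b_iu$, using a quadratic partition of unity on the unit scale. Away from the bodies we first subtract the local mean of $u$, which changes $Pu$ only by a multiple of $V$. The lower order terms are then $O(\cH^2)$. Since $u$ is real, Lemma~\ref{l:red} controls both signs of $\xi$. Thus \eqref{flux} gives
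\begin{equation}\label{D}
\cD:=\sum_i\|b_i\p^{k+1}u\|_{L^2}\lesssim\cB+\cH+\omega\cE .
\end{equation}

Three standard estimates complete the argument. First, $\{\Phi=\sigma\}$ lies in the domain of dependence of the part outside $\cL$ of any slice $\Phi=\sigma'\in[\sigma-2,\sigma-1]$. Hence
\[
E_k(\sigma)\lesssim\cD+\cH .
\]
Second, the layers are foliated by space-like cylinders. Energy estimates in both directions of $|y_a|$, with the fluxes through the two ends bounded by $\cE$, give
\[
\cF:=\|u\|_{H^{k+1}(I\times\cL)}\lesssim\cD+\cH+\cE .
\]
Third, by interpolation, $\cH\le\e(\cF+\cE)+C_\e\cB$.

Combining these with \eqref{D}, for small $\e$ we obtain $E_k(\sigma)\lesssim C_\e\cB+(\e+\omega)\cE$. We fix $\e$ depending only on $k$, then take $\eta$ small and $T$ large. Taking the supremum over $\sigma$ gives \eqref{top}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:energy}]
Combine \eqref{LE} with \eqref{top} for $k=\ell$ and $\Lambda=2$. For large $T$ the last term in \eqref{LE} is absorbed, so
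\[
\sup_{[T,2T]}E_\ell+\|u\|_{LE^{1,0}[T,2T]}\le CE_\ell(T).
\]
By iteration the left side is $O((T/\sigma_0)^A)E_\ell(\sigma_0)$ for some $A\ge2$. For $k>\ell$ we use \eqref{top} with $\Lambda=\max(2,C_k)$, and get
\[
\sup_{[T,\Lambda T]}E_k\le\Lambda E_k(T)+c_k(T/\sigma_0)^AE_\ell(\sigma_0).
\]
Iterating, and using the local theory before the time $T(k,\Lambda)$, we find that $E_k(\sigma)\lesssim(\sigma/\sigma_0)^AE_k(\sigma_0)$ with the same $A$.
\end{proof}

\section{Conclusion}\label{s:end}

\subsection{The leading term}
We prove Theorem~\ref{t:tail}. For compactly supported data the source in \eqref{source} has compact support. Let $u_\lambda=\lambda^2(\kappa u)(\lambda t,\lambda x)$. Since $u\in\cA_2$, these functions are bounded in $L^1_{loc}$, and they tend to zero locally uniformly off the light cone. In the notation of Section~\ref{s:point},
\[
-\Box(\kappa u)=\p_t^2F_2+\p_tF_1+(F_0-\psi f+F_{in}).
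\]
The last bracket is integrable; let $c$ be its integral. The $L^1$ norms of $F_1$ and $F_2$ on $t\lesssim\lambda$ are $O(\log\lambda)$ and $O(\lambda)$. It follows that $-\Box u_\lambda\to c\delta_0$, and so $u_\lambda\to cG$ in distributions.

Let $L_\lambda$ be obtained from $L$ by replacing each coefficient $l$ of order $j$ by $\lambda^{3-j}l(\lambda\,\cdot)$. By Huygens' principle, on compact subsets of $\{r<t\}$ and for large $\lambda$,
\[
\lambda^3u^\flat(\lambda\,\cdot)=G*L_\lambda(\psi u_\lambda).
\]
Only a compact part of the support of $\psi u_\lambda$, away from the origin, contributes. There the coefficients of $L_\lambda$ are bounded in $C^\infty$. By \eqref{mass} they converge near the light cone to those of
\[
L_0=-\sum2M_a\,r_a^{-2}(\p_{s_a}+\p_{r_a})\,r_a\,(\p_{s_a}+\p_{r_a}),
\]
each summand being written in the inertial frame of velocity $\bv_a$. Hence $\lambda^3u^\flat(\lambda\,\cdot)\to c\,G*L_0G$ in distributions in $r<t$. By Lemma~\ref{l:flat} the convergence is locally uniform.

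By Lorentz invariance, $L_0G=-\sum2M_a\delta(s_a-r_a)/(4\pi r_a^4)$ away from the origin. The formula for radial solutions gives, in $r<t$,
\[
G*\frac{\delta(s_a-r_a)}{4\pi r_a^4}=\frac1{8\pi r_a}\int_{(s_a-r_a)/2}^{(s_a+r_a)/2}\frac{d\xi}{\xi^3}=\frac{s_a}{\pi(t^2-r^2)^2}.
\]
Since $\sum M_as_a=p_0t-\mathbf p\cdot x$, \eqref{tail} follows from \eqref{uflat}.

It remains to find data with $c\ne0$. Let $v=\beta(t-r)/(4\pi r)$, where $\beta\in C_0^\infty$ has integral $1$. For large $t$ we have $Pv=Lv$. Let $v_T$ be the forward solution with the source $f_T=-\chi_{>T}(t)Lv$. By \eqref{Lform} and \eqref{q}, the seminorms of $f_T$ in (F1) and (F2) tend to zero as $T\to\infty$. The operators $\chi_{>T}L$ satisfy these two relations uniformly, so the proof of Lemma~\ref{l:flat} gives (F3) uniformly in $T$.

Thus $v_T\to0$ in $\cA_{-B-4}$, and $v_T$ is bounded in $\cA_2$. Consequently $v_T\to0$ in $\cA_{3/2}$, and the rescalings of $v_T$ are small in $L^1_{loc}$ uniformly in $\lambda$. The rescalings of $v$ tend to $G$. So $v+v_T$ is a solution for $t\ge2T$, with bounded support on each slice, whose constant $c$ tends to $1$ as $T\to\infty$. This proves Theorem~\ref{t:tail}.

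\subsection{Kerr black holes}
Consider a Kerr metric with $|\mathfrak a|<M$ on $r\ge R_a$, where $r_-<R_a<r_+$. We choose a time function which is regular at the future horizon and equals $t-2M\log r$ for large $r$, in Boyer-Lindquist coordinates. Then
\[
g_a=m+\frac{2M}r(ds-dr)^2+S(r^{-2}).
\]
So this is a body, and superpositions satisfy \eqref{mass}.

For $|\mathfrak a|\ll M$ the estimate \eqref{wle} is contained in \cite{MMTT}, \cite{TT}. Integrated decay in the full subextremal range is due to Dafermos-Rodnianski-Shlapentokh-Rothman \cite{DRS}. We use the spectral form of the result, from \cite[Sections 2 and 4]{H}: forward solutions are given by integrating the resolvent over real frequencies $\tau$, and the resolvent, cut off to bounded $r$, has norm at most $C_k\la\tau\ra^{C_k}$ on $H^k$ for all large $k$ and all real $\tau$. Plancherel's theorem gives \eqref{wle}. The choice of $R_a$ does not matter, by energy estimates across the space-like cylinders $r=const<r_+$.

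Finally we verify (R). Consider a future null geodesic with energy $e\le0$, angular momentum $l$ and Carter constant $\mathcal K\ge0$. Put $\varpi=(r^2+\mathfrak a^2)e-\mathfrak al$. In Mino time,
\[
(r')^2=\varpi^2-(r^2-2Mr+\mathfrak a^2)\mathcal K,\qquad r''=2re\varpi-(r-M)\mathcal K .
\]
In $r>r_+$ we have $\varpi>0$, because $(r^2+\mathfrak a^2)\p_t+\mathfrak a\p_\varphi$ is future time-like. If $\mathcal K=0$, then $l=\mathfrak ae\sin^2\vartheta$ and $\varpi=e(r^2+\mathfrak a^2\cos^2\vartheta)\le0$, which is impossible there. Hence $r''\le-(r_+-M)\mathcal K<0$ outside the horizon, and $r$ reaches $r_+$ at a finite parameter. The crossing is transversal, since $\varpi$ is nonincreasing in $r$ and so $\varpi(r_+)>0$.

In $R_a\le r<r_+$ the function $r$ is a decreasing time function, so the geodesic reaches the boundary. The only remaining geodesics are the generators of the horizon. Along them $ds(\dot\gamma)$ decays exponentially in $s$, because the surface gravity is positive. This proves (R), and Corollary~\ref{c:kerr} follows from Theorems~\ref{t:energy} and \ref{t:tail}.

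\end{document}
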